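# THE DEGREE OF THE BIRKHOFF STANDARD FORM OF A LINEAR DIFFERENTIAL SYSTEM

Claude

*Autonomous unpublished manuscript*

## Contents

0. Introduction
1. Lattices and bundles
2. Cyclic lattices
3. Modifications along a cyclic vector
4. The extremal systems

References

## 0. Introduction

**0.1. Motivation and aim.** Consider a system of $n$ linear equations,
$$
z\,y'=z^r(C_0+C_1z^{-1}+C_2z^{-2}+\cdots)\,y,\qquad r\ge 1,\tag{0.1}
$$
where the series converges near $\infty$. We say that it has *dimension* $n$ and *Poincaré rank* $r$. A linear change of unknowns, meromorphic at $\infty$, always turns (0.1) into a polynomial system,
$$
z\,y'=(B_0+B_1z+\dots+B_Rz^R)\,y.\tag{0.2}
$$
We call (0.2) a *Birkhoff form of degree $R$*. It is *non-resonant* if no two eigenvalues of $B_0$ differ by a non-zero integer. In that case it has a fundamental solution $H(z)z^{B_0}$ with $H$ entire.

How small can $R$ be made? The question goes back to Birkhoff [3], who aimed at $R=r$. Define the *block size* $e$ of (0.1) as the largest dimension of an irreducible constituent of the system over the field of germs of meromorphic functions at $\infty$. We show that the answer is governed by the ratio $e/n$. Degree about $(1+e/n)r$ is always attainable. This is optimal for non-resonant forms, and it is optimal for arbitrary forms when $e/n\le 1/2$.

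**0.2. History.** Birkhoff's argument gives $R=r$ when the monodromy is diagonalizable, even with a transformation that is holomorphically invertible at $\infty$. Gantmacher [6] and Masani [9] showed that such transformations do not suffice in general, and attention turned to meromorphic ones.

Turrittin [11] obtained $R=r$ when $C_0$ has distinct eigenvalues. The same conclusion was reached by Jurkat, Lutz and Peyerimhoff [7] for $n=2$, by Balser [2] for $n=3$, and by Bolibrukh [4] for irreducible systems. For arbitrary systems, the best published bound that I know is that of V'yugin and Gontsov [12], which grows like the product $re$.

**0.3. The results.** The first theorem is an upper bound valid for every system.

**Theorem A.** *A system of dimension $n$, Poincaré rank $r$ and block size $e$ has a non-resonant Birkhoff form of degree at most*
$$
r+\lceil re/n\rceil+1.
$$

Thus, for blocks of a given size, the bound improves as the dimension grows. For instance, degree $r+2$ suffices for any system once enough trivial equations have been appended to it. The second theorem gives lower bounds.

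**Theorem B.** *Let $r\ge1$ and $e\ge2$, and put $s:=r-1/e$.*

1. *For every $n\ge e$ there is a system of dimension $n$, Poincaré rank $r$ and block size $e$, all of whose non-resonant Birkhoff forms have degree*
$$R>s+\frac{(e-1)s-1}{n-1}.$$
2. *For every $n\ge 2e$ there is such a system, all of whose Birkhoff forms, resonant or not, have degree*
$$R>s+\frac{(e-2)s-1}{n-1}.$$

For $0<\lambda\le1$, let $R(\lambda,r)$ be the least degree that suffices for all systems of Poincaré rank $r$ with $e\le\lambda n$, in all dimensions. Define $R^0(\lambda,r)$ likewise, using only non-resonant forms.

**Theorem C.** *For all $r\ge1$ and $0<\lambda\le 1$,*
$$
\lceil(1+\lambda)r\rceil\le R^0(\lambda,r)\le\lceil(1+\lambda)r\rceil+1.
$$
*If $\lambda\le 1/2$, the same inequalities hold for $R(\lambda,r)$.*

In particular, no bound of the form $r+\text{constant}$ holds, however small $\lambda$ is. I do not determine which of the two consecutive values in Theorem C occurs. Nor do I determine $R(\lambda,r)$ for $\lambda>1/2$. In that range the theorems give only
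$$
\lceil 3r/2\rceil\le R(\lambda,r)\le\lceil(1+\lambda)r\rceil+1 .
$$

A Birkhoff form amounts to an extension of the system to a trivial vector bundle on $\mathbf P^1$. In Sect. 1 we bound the instability of a standard extension. In Sect. 2 we deform that extension until the leading term at $\infty$ has a cyclic vector. In Sect. 3 we use a general cyclic vector to remove the instability. This step mixes all the constituents, which produces the factor $1/n$. Section 4 contains the lower bounds.

Throughout, $u:=1/z$, $\mathcal O:=\mathbf C[[u]]$, $K:=\mathbf C((u))$ and $\partial:=z\,d/dz$. "General" means lying in a suitable dense Zariski open set.

## 1. Lattices and bundles

**1.1. Preliminaries.** A *module* will mean a free $\mathbf C[z,z^{-1}]$-module $M$ of finite rank, with an additive operator $\theta$ such that $\theta(af)=(\partial a)f+a\,\theta f$, and with a regular singularity at $0$. Restriction to a neighbourhood of $\infty$ is an equivalence between modules and germs of meromorphic systems at $\infty$; see [10, Ch. 12]. So a Birkhoff form of degree at most $R$ is a basis of $M$ in which the matrix of $\theta$ is a polynomial of degree at most $R$.

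Put $\widehat M:=M\otimes K$. A *logarithmic lattice* is a $\theta$-stable $\mathbf C[z]$-submodule $L\subset M$ spanned by a basis of $M$. A *lattice* is an $\mathcal O$-submodule $\Lambda\subset\widehat M$ spanned by a basis of $\widehat M$. It has *order $R$* if $z^{-R}\theta\Lambda\subseteq\Lambda$.

Gluing $L$ and $\Lambda$ gives a vector bundle $E=E(L,\Lambda)$ on $\mathbf P^1$. This construction does not involve $\theta$. By the Birkhoff–Grothendieck theorem, there are a basis $b_1,\dots,b_n$ of $L$ and integers $t_1\ge\dots\ge t_n$ such that the $z^{t_i}b_i$ form a basis of $\Lambda$. Then $E\cong\bigoplus\mathcal O_{\mathbf P^1}(t_i)$. We call the numbers $t_i-t_{i+1}$ the *gaps* of $E$.

If $E$ is trivial and $\Lambda$ has order $R$, then the $b_i$ give a Birkhoff form of degree at most $R$. Up to sign, $B_0$ is the matrix of $\theta$ on $L/zL$. Every Birkhoff form arises in this way.

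Let $\operatorname{res}\Lambda$ be the constant term of the trace of the matrix of $\theta$ in a basis of $\Lambda$. It is independent of the basis. Computing with the basis $z^{t_i}b_i$, we get
$$
\deg E(L,\Lambda)=\operatorname{res}\Lambda-\operatorname{tr}(\theta\mid L/zL).\tag{1.1}
$$

Write $\mu$ for degree divided by rank. For a subbundle $W\subset E$ of rank $k$, with $0<k<n$, put
$$
\delta(W):=\mu(W)-\mu(E/W)=\frac{n\,(\deg W-k\mu(E))}{k(n-k)}.
$$
We write $\delta(E)<c$ if $\delta(W)<c$ for all such $W$.

The lattices lying between two given lattices form a projective variety. A *family* of lattices is an algebraic map to such a variety. With $L$ fixed, it gives a family of bundles. By semicontinuity, the conditions "$\delta(E)<c$" and "$E$ is trivial" are open in families.

**Lemma 1.** *Suppose that a differential module over $K$ has a lattice of order $R\ge0$, and put $D:=z^{-R}\theta$. For any vector $g$, the $\mathcal O$-module $\sum_{i\ge0}\mathcal O D^ig$ is $D$-stable and has a basis of the form $g,Dg,\dots,D^{m-1}g$.*

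*Proof.* This $\mathcal O$-module is $D$-stable by the Leibniz rule. It lies in a multiple of the given lattice, so it is free of some finite rank $m$. Its reduction modulo $u$ is an $m$-dimensional space, spanned by the iterates of $g$ under the linear map induced by $D$. The first $m$ iterates therefore form a basis, and Nakayama's lemma applies. ∎

**1.2. The formal classification.** Let $x^p=u$ and $q\in\mathbf C[x^{-1}]$. Denote by $T(p,q)$ the $K$-vector space $\mathbf C((x))$ with the operator $\theta=\partial+q$. We use the following classical theorem; see [8] and [10, Ch. 3].

**Theorem 2** (Turrittin, Levelt).

1. *$T(p,q)$ is irreducible if and only if the conjugates $q(\zeta x)$, for $\zeta^p=1$, are distinct. Every irreducible differential module over $K$ has this form.*
2. *Every differential module over $K$ is a sum $\bigoplus T\otimes_{\mathbf C}U_T$, where the $T$ are non-isomorphic irreducibles and each $U_T$ is a vector space with a nilpotent operator. Its submodules are the sums $\bigoplus T\otimes U'_T$, with $U'_T\subseteq U_T$ invariant.*
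3. *On any differential module over $K$, the kernel and the cokernel of $\theta$ have the same finite dimension over $\mathbf C$.*

Apply (3) to $\operatorname{Hom}_K(T,T')$, with the operator $\nabla\phi:=\theta\phi-\phi\theta$, where $T$ and $T'$ are irreducible. By Schur's lemma, $\nabla$ is surjective if $T\not\cong T'$. If $T=T'$, its cokernel has dimension one. The identity spans that cokernel, since the trace of $\nabla\phi$ has no constant term.

**1.3. A first estimate.**

**Lemma 3** (Bolibrukh [4]). *Let $M$ be irreducible of rank $n$, let $L$ be a logarithmic lattice, and let $\Lambda$ have order $r$. Then a subbundle of rank $k$ of $E=E(L,\Lambda)$ has degree at most $k\mu(E)+rk(n-k)/2$.*

*Proof.* Write $\theta b_j=\sum a_{ij}b_i$. Then $a_{ij}$ is a polynomial of degree at most $r+t_i-t_j$. If $t_k-t_{k+1}>r$, then $b_1,\dots,b_k$ span a submodule, which is impossible. Hence all gaps are at most $r$. A subbundle of rank $k$ has degree at most $t_1+\dots+t_k$, and
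$$
t_1+\dots+t_k-k\mu(E)=\frac1n\sum_{i\le k<j}(t_i-t_j)\le \frac{rk(n-k)}2.\qquad∎
$$

From here to the end of Sect. 2, let $M$ be the module of a system of dimension $n$, Poincaré rank $r$ and block size $e$. Let $L$ be the logarithmic lattice for which the eigenvalues of $\theta$ on $L/zL$ have real part in $[0,1)$.

Decompose $\widehat M$ as in Theorem 2. In each $T=T(p,q)$, the lattice $\mathbf C[[x]]$ has order $r$, since otherwise $z^{-r}\theta$ would preserve no lattice of $T$. Adding $1/p$ to $q$ preserves the isomorphism class of $T$ and adds $1$ to $\operatorname{res}\mathbf C[[x]]$. So we may assume that $\operatorname{res}\mathbf C[[x]]$ has real part in $[0,1)$. Put
$$
\Lambda_0:=\bigoplus_T\mathbf C[[x]]\otimes U_T .
$$
This is a lattice of order $r$.

**Proposition 4.** $\delta(E(L,\Lambda_0))<2+re/2$.

*Proof.* A composition series of $M$ filters the bundle, with quotients $E_j$ of ranks $e_j\le e$. By Theorem 2(2), the lattice of $E_j$ at $\infty$ is again a sum of the chosen lattices $\mathbf C[[x]]$. Thus both terms on the right of (1.1) have real part in $[0,e_j)$. It follows that $\mu_j:=\mu(E_j)$ lies in $(-1,1)$.

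Let $W$ have rank $k$, and let $k_j$ be the rank of the subsheaf it induces in $E_j$. By Lemma 3,
$$
\deg W\le\sum k_j\mu_j+\frac r2\sum k_j(e_j-k_j).
$$
By the Cauchy–Schwarz inequality,
$$
\sum k_j(e_j-k_j)\le e\sum\Big(k_j-\frac{k_j^2}{e_j}\Big)\le\frac{e\,k(n-k)}n.
$$
Therefore
$$
\delta(W)\le\frac{\sum k_j\mu_j}{k}-\frac{\sum(e_j-k_j)\mu_j}{n-k}+\frac{re}2<2+\frac{re}2.\qquad∎
$$

## 2. Cyclic lattices

Put $D:=z^{-r}\theta$. A lattice $\Lambda$ of order $r$ is *cyclic* if the endomorphism of $\Lambda/u\Lambda$ induced by $D$ has a cyclic vector. The existence of cyclic lattices is classical; Frenkel and Zhu [5] treat the analogous question for reductive groups. We need to reach one from $\Lambda_0$ by small deformations. The model for this is the theorem that a torsion-free sheaf of rank one on an integral plane curve is a limit of line bundles [1].

Write $\operatorname{ord}$ for the $x$-adic valuation.

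**Lemma 5.** *Let $T=T(p,q)$ be irreducible, and let $P=\sum_{i<p}a_i\theta^i$ be a non-zero operator with $a_i\in K$. Write its action on $T$ as $\sum c_j\partial^j$, with $c_j\in\mathbf C((x))$. Then $\operatorname{ord}c_0<\operatorname{ord}c_j$ for all $j\ge1$.*

*Proof.* Otherwise the indicial polynomial of $\sum c_j\partial^j$ is not constant. The Frobenius recursion then gives a formal solution $x^\alpha\phi$, with $\alpha\in\mathbf C$ and $0\ne\phi\in\mathbf C[[x]]$. In other words, $P$ kills the vector $\phi$ of $T(p,q-\alpha/p)$. That vector generates a non-zero submodule of dimension less than $p$, contrary to Theorem 2(1). ∎

**Lemma 6.** *Let $T$ be one of the irreducible constituents of $\widehat M$. There is a family of lattices in $T$, parametrized by $\varepsilon\in\mathbf C$, that equals $\mathbf C[[x]]$ for $\varepsilon=0$ and consists of cyclic lattices of order $r$ for $\varepsilon\neq0$.*

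*Proof.* Let $\mathcal P$ be the $\mathcal O$-span of $1,D,\dots,D^{p-1}$. For $g\ne0$, Lemma 1 and the irreducibility of $T$ show that $\mathcal Pg$ is a cyclic lattice of order $r$. By Lemma 5,
$$
\operatorname{ord}(Pg)=\operatorname{ord}(P1)+\operatorname{ord}g\qquad(P\in\mathcal P).
$$
So the set of valuations of non-zero elements of $\mathcal Pg$ is the translate by $\operatorname{ord}g$ of a fixed set. That set is bounded below and contains all large integers.

Choose $a\in\mathbf Z$ so that, when $\operatorname{ord}g=a$, these valuations $s_1<s_2<\cdots$ satisfy $s_i=i-1$ for all $i$ greater than some $\ell$. Write $s_i=i-1-\nu_i$. Then $\nu$ is a partition with at most $\ell$ parts.

By Lemma 5, we can choose $P_1,\dots,P_\ell\in\mathcal P$ such that
$$
P_i(x^af)=x^{s_i}(f+xQ_if),
$$
where the $Q_i$ are polynomials in $\partial$ with coefficients in $\mathbf C[[x]]$. If $\operatorname{ord}g=a$, then $\mathcal Pg$ contains $x^\ell\mathbf C[[x]]$, and the quotient has basis $P_1g,\dots,P_\ell g$.

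Let $\psi=\sum\psi_jx^j$ be a polynomial with $\psi_0=1$. Put $\psi_j:=0$ for $j<0$, and let $g_\varepsilon:=x^a\psi(x/\varepsilon)$. The coefficient of $x^m$ in $\varepsilon^{-s_i}P_ig_\varepsilon$ is
$$
\varepsilon^{-m}\big(\psi_{m-s_i}+O(\varepsilon)\big).
$$
Hence the Plücker coordinate of $\mathcal Pg_\varepsilon/x^\ell\mathbf C[[x]]$ indexed by $m_1<\dots<m_\ell<\ell$ is
$$
\varepsilon^{-(m_1+\dots+m_\ell)}\big(\det(\psi_{m_j-s_i})+O(\varepsilon)\big).
$$
The sum of the $m_j$ is largest precisely when $m_j=j-1$. The determinant is then $\det(\psi_{\nu_i-i+j})$. This is the Jacobi–Trudi expression for the Schur function of $\nu$, so it is non-zero for a suitable $\psi$. For such a $\psi$, the lattice $\mathcal Pg_\varepsilon$ tends to $\mathbf C[[x]]$ as $\varepsilon\to0$. ∎

**Proposition 7.** *There is a cyclic lattice $\Lambda\subset\widehat M$ of order $r$ such that $\delta(E(L,\Lambda))<2+re/2$.*

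*Proof.* Choosing bases of the $U_T$, write $\widehat M=T_1\oplus\dots\oplus T_m$ as a $K$-vector space, and $\theta=\theta_0+Z$. Here $\theta_0$ is the sum of the operators of the irreducibles $T_i$, and $Z$ is strictly lower triangular by blocks. The blocks of $Z$ are *scalar*: they are constant multiples of the identity between copies of the same irreducible, and zero otherwise.

Deform each summand of $\Lambda_0$ by Lemma 6, using the same deformation for all copies of one irreducible. By Proposition 4 and openness, we obtain a lattice $\Lambda'=\bigoplus\Lambda_i$ with $\delta(E(L,\Lambda'))<2+re/2$. Each $\Lambda_i$ has order $r$ in $T_i$ and has a basis
$$
g_i,\ D_0g_i,\ \dots,\ D_0^{p_i-1}g_i,\qquad D_0:=z^{-r}\theta_0 .
$$
Every matrix with scalar blocks preserves $\Lambda'$.

Let $S$ be the $K$-linear map that sends $D_0^{p_i-1}g_i$ to $g_{i+1}$ for $i<m$, and kills the other basis vectors. We look for a unipotent lower triangular $\Phi_\varepsilon$, and a strictly lower triangular $Z_\varepsilon$ with scalar blocks, such that
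$$
(\theta_0+Z)\,\Phi_\varepsilon=\Phi_\varepsilon\,(\theta_0+\varepsilon z^rS+Z_\varepsilon).\tag{2.1}
$$
For $i>j$, the $(i,j)$ block of (2.1) expresses $\nabla(\Phi_\varepsilon)_{ij}-(Z_\varepsilon)_{ij}$ in terms of the given data and of blocks nearer to the diagonal.

By the remark after Theorem 2, the map $(\phi,c)\mapsto\nabla\phi-c$, where $c$ is a scalar block, is surjective. Fix a $\mathbf C$-linear right inverse that sends each scalar block $c$ to $(0,-c)$. Induction on $i-j$ now solves (2.1). The solution is polynomial in $\varepsilon$, with $\Phi_0=1$ and $Z_0=Z$.

By (2.1), the lattice $\Phi_\varepsilon\Lambda'$ has order $r$. Since $r\ge1$, the operator $D$ acts on its reduction as $D_0+\varepsilon S$ acts on $\Lambda'/u\Lambda'$. For $\varepsilon\neq0$, the vector $g_1$ is cyclic for the latter operator. By openness, $\Lambda:=\Phi_\varepsilon\Lambda'$ has the required properties for general $\varepsilon$. ∎

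## 3. Modifications along a cyclic vector

**3.1. Two lemmas.** If $W\subset E(L,\Lambda)$ is a subbundle, let $\overline W\subset\Lambda/u\Lambda$ be its fibre at $\infty$. When $\Lambda$ is changed, we keep the letter $W$ for the subbundle with the same generic fibre.

**Lemma 8.** *Let $f_0,\dots,f_{n-1}$ be a basis of $\Lambda$, and let $m_0\le\dots\le m_{n-1}$ be integers. Suppose that $W$ has rank $k$ and that $\overline W$ is complementary to the span of $f_0,\dots,f_{n-k-1}$. Then replacing $\Lambda$ by $\bigoplus\mathcal Ou^{m_i}f_i$ lowers $\deg W$ by $m_{n-k}+\dots+m_{n-1}$.*

*Proof.* The lattice of $W$ at $\infty$ has a basis of vectors $w_i\in f_i+\sum_{j<n-k}\mathcal Of_j$, for $i\ge n-k$. The vectors $u^{m_i}w_i$ form part of a basis of the new lattice. So they span its intersection with $W\otimes K$. ∎

**Lemma 9.** *Let $A$ be an endomorphism of an $n$-dimensional complex vector space $V$, with a cyclic vector $g_0$. Let $V'\subseteq V$ have dimension $k$. For general $g\in V$, the vectors $g,Ag,\dots,A^{n-k-1}g$ span a complement of $V'$.*

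*Proof.* Let $\xi_1,\dots,\xi_{n-k}$ be a basis of the linear forms vanishing on $V'$. Since $g_0$ is cyclic, the entire functions $\tau\mapsto\xi_j(\exp(\tau A)g_0)$ are linearly independent. Their Wronskian is therefore non-zero at some $\tau$. Thus $\det(\xi_j(A^ig))\ne0$ for $g=\exp(\tau A)g_0$, and hence for general $g$. ∎

**3.2. The constant case.** In this subsection no derivation is involved. Let $A$, $V$ and $g_0$ be as in Lemma 9. Let $L\subset V((u))$ be the $\mathbf C[z]$-span of a $K$-basis, and let $h\ge1$ be an integer such that
$$
\delta\big(E(L,V[[u]])\big)<2+hn/2.\tag{3.1}
$$
For $g\in V[[u]]$ with $g(0)$ cyclic for $A$, put
$$
\Lambda(g):=\bigoplus_{i=0}^{n-1}\mathcal Ou^{ih}A^ig .
$$

**Lemma 10.** *For some such $g$, all gaps of $E(L,\Lambda(g))$ are at most $1$.*

*Proof.* The connected group $G:=(\mathcal O[A]/u^{nh})^\times$ parametrizes the lattices $\Lambda(\gamma g_0)=\gamma\Lambda(g_0)$. The splitting type of the corresponding bundles is constant on a dense open set $\Omega\subseteq G$. Suppose that this type has $t_k-t_{k+1}\ge2$. Let $W_\gamma$ be the sum of the first $k$ summands. By cohomology and base change, the $W_\gamma$ form a subbundle on $\mathbf P^1\times\Omega$.

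We claim that the generic fibre of $W_\gamma$ does not depend on $\gamma$. Fix $\gamma\in\Omega$, and put $H:=\mathcal Hom(W_\gamma,E/W_\gamma)$. Let $H_0$ be its module of sections over the affine line, and let $H_\infty$ be its lattice at $\infty$. All summands of $H$ have degree at most $-2$. So, in a suitable basis,
$$
H_0=\bigoplus\mathbf C[z],\qquad H_\infty=\bigoplus u^{c_j}\mathcal O,\qquad c_j\ge2 .
$$

A tangent vector at $\gamma$ has the form $(1+\tau a)\gamma$, with $a\in\mathcal O[A]$ and $\tau^2=0$. Let $\bar a\in H_0\otimes K$ be the map induced by $a$. Over the affine line, the first-order variation of $W_\gamma$ in this direction is an element $\phi_a\in H_0$. The varied $W_\gamma$ is also a subbundle at $\infty$, where the lattice has been multiplied by $1+\tau a$. This means that
$$
\phi_a-\bar a\in H_\infty .
$$

Consequently the maps $\bar a$ form an $\mathcal O$-submodule of $H_0+H_\infty$. No element of $H_0+H_\infty$ has a term $u^{c_j-1}$ in its $j$-th coordinate. If the $j$-th coordinate of some $\bar a$ had valuation less than $c_j$, then multiplying by a non-negative power of $u$ would create such a term. Thus $\bar a\in H_\infty$, and so $\phi_a\in H_0\cap H_\infty=0$. The derivative of $\gamma\mapsto W_\gamma$ vanishes on the connected variety $\Omega$, which proves the claim.

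Let $W\subset E(L,V[[u]])$ be the subbundle with this fixed generic fibre. By Lemma 9, for general $\gamma$ we may apply Lemma 8 with $f_i=A^i\gamma g_0$ and $m_i=ih$. Passing to $\Lambda(\gamma g_0)$ then lowers $\mu(W)$ by $h(2n-k-1)/2$, and lowers the slope of the quotient by $h(n-k-1)/2$. So it lowers $\delta(W)$ by $hn/2$.

By (3.1), we get $\delta(W_\gamma)<2$. But $\delta(W_\gamma)\ge t_k-t_{k+1}\ge2$, a contradiction. ∎

Lemma 10 is close in spirit to Zhu's theorem [13] on torus-fixed subschemes of affine Schubert varieties, although we do not use that theorem. The next step is a variant of the classical lemma of Sauvage, and of Bolibrukh's use of it in [4].

**Proposition 11.** *There are $g\in V[[u]]$, with $g(0)$ cyclic for $A$, and integers $c_0,\dots,c_{n-1}$, with $c_{i+1}-c_i\in\{h,h+1\}$, such that $E(L,\bigoplus\mathcal Ou^{c_i}A^ig)$ is trivial.*

*Proof.* Take $\Lambda'=\Lambda(g')$ as in Lemma 10. Let $t_1\ge\dots\ge t_n$ be the splitting type, and let $W_k$ be the sum of the first $k$ summands in a fixed splitting.

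Put $A':=u^hA$. Then $\Lambda'=\mathcal O[A']g'$, so $A'$ has a cyclic vector on $\Lambda'/u\Lambda'$. By Lemma 9, there is $g\in\Lambda'$ such that the vectors $f_i=(A')^ig$ form a basis satisfying the hypothesis of Lemma 8 for every $W_k$. This $g$ is the product of $g'$ by a unit of $\mathcal O[A']$. Hence $g(0)$ is cyclic for $A$.

Apply Lemma 8 with $m_i:=t_{n-i}$. In the new bundle every $W_k$ has degree $0$. The bundle is thus an iterated extension of copies of $\mathcal O_{\mathbf P^1}$, and so it is trivial. Take $c_i:=ih+m_i$. ∎

**3.3. The general case.**

*Proof of Theorem A.* Let $L$ be as in Subsect. 1.3 and $\Lambda$ as in Proposition 7. Put $h:=\lceil re/n\rceil$. Choose a basis $b_i$ of $L$ such that the vectors $v_i:=z^{t_i}b_i$ form a basis of $\Lambda$, and let $V$ be their complex span. Then
$$
\Lambda=V[[u]],\qquad L=\bigoplus\mathbf C[z]\,z^{-t_i}v_i,\qquad D=A(u)+u^r\partial .
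$$
Here $A(u)$ is a matrix of power series, and $A:=A(0)$ has a cyclic vector. Inequality (3.1) holds because $hn\ge re$. Let $g$ and the $c_i$ be given by Proposition 11.

Put $D_\varepsilon:=A(\varepsilon u)+\varepsilon^ru^r\partial$, and consider the family of lattices
$$
\bigoplus_{i=0}^{n-1}\mathcal Ou^{c_i}D_\varepsilon^ig .
$$
Together with $L$, it gives the trivial bundle for $\varepsilon=0$. It therefore does so for some $\varepsilon\ne0$ as well.

The substitution $u\mapsto u/\varepsilon$ preserves $L$ and turns $D_\varepsilon$ into $D$. Hence $E(L,\Lambda'')$ is trivial, where
$$
\Lambda'':=\bigoplus\mathcal Ou^{c_i}f_i,\qquad f_i:=D^i\big(g(u/\varepsilon)\big).
$$

It remains to bound the order of $\Lambda''$. The $f_i$ form a basis of $\Lambda$, and
$$
u^{h+1}D(u^{c_i}f_i)=u^{c_i+h+1}(Df_i-c_iu^rf_i).
$$
For $i<n-1$, this lies in $\Lambda''$ because $Df_i=f_{i+1}$ and $c_{i+1}\le c_i+h+1$. For $i=n-1$, it lies in $\Lambda''$ because $Df_{n-1}\in\Lambda$ and $c_{n-1}$ is the largest of the $c_i$.

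Thus $\Lambda''$ has order $r+h+1$. The resulting Birkhoff form is non-resonant by the choice of $L$. ∎

## 4. The extremal systems

**4.1. The construction.** Fix $r\ge1$ and $e\ge2$, and put $d:=re-1$ and $s:=d/e$. Let $N$ be the module with basis $f_0,\dots,f_{e-1}$ and
$$
\theta f_i=f_{i+1}\quad(i<e-1),\qquad\theta f_{e-1}=z^df_0 .
$$
On $\widehat N$ define $\deg\sum a_if_i:=\max(\deg a_i+is)$, where $\deg z=1$. Then
$$
\deg\theta w=\deg w+s\qquad(w\neq0).
$$
Since $d$ is prime to $e$, the numbers $0,s,\dots,(e-1)s$ are distinct modulo $\mathbf Z$. Hence, for $w\ne0$ and $a_i\in K$,
$$
\deg\sum_{i<e}a_i\theta^iw=\deg w+\max_i(\deg a_i+is).\tag{4.1}
$$
In particular, $\widehat N$ is irreducible, and so is $N$.

Identify $\widehat N$ with some $T(e,q)$. The equation $\theta^ef_0=z^df_0$ forces $\operatorname{ord}q=-d$. So the function $-\operatorname{ord}/e$ also satisfies (4.1), and it differs from $\deg$ by a constant.

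Let $N_2:=N\oplus\eta N$, where $\eta^2=0$, with the $\eta$-linear operator
$$
\theta f_i=f_{i+1}+\eta f_i\quad(i<e-1),\qquad\theta f_{e-1}=(z^d+\eta)f_0+\eta f_{e-1}.
$$
It is an extension of $N$ by $N$. Let $F:=\mathbf C[z,z^{-1}]^m$, with $\theta=\partial+\frac12$. We consider $M:=M'\oplus F$, of rank $n$, in two cases.

- *Case 1:* $M'=N$ and $m=n-e$. Put $\kappa:=0$, and let $\iota\colon N\to M$ be the inclusion.
- *Case 2:* $M'=N_2$ and $m=n-2e$. Put $\kappa:=1$, and let $\iota(w):=\eta w$.

In both cases let $\pi\colon M\to N$ be the natural projection. The block size of $M$ is $e$. Replacing each $f_i$ by $z^{-ri}f_i$ gives a system of Poincaré rank $r$.

**4.2. Lattices at the two singular points.**

**Lemma 12.** *Let $\Lambda\subset\widehat M$ have order $R$, and let $\rho$ be the largest degree of an element of $\pi(\Lambda)$. Then $\iota(w)\in\Lambda$ whenever*
$$
\deg w\le\rho-\kappa s-(n-1)(R-s).
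$$

*Proof.* Since $z^{-R}\theta$ preserves $\pi(\Lambda)$, we have $R\ge s$. Choose $g\in\Lambda$ such that $w_0:=\pi(g)$ has degree $\rho$. We first find $g_1\in\Lambda$ whose component in $\widehat M'$ is $\iota(w_1)$, with
$$
\deg w_1\ge\rho-\kappa\big(s+e(R-s)\big).\tag{4.2}
$$
In Case 1, take $g_1:=g$.

In Case 2, let $P=\theta^e+\sum_{i<e}a_i\theta^i$ be the operator that kills $w_0$ in $\widehat N$. By (4.1), $\deg a_i\le(e-i)s$. So $z^{-eR}P$ preserves $\Lambda$. Moreover, the formal derivatives of $P$ with respect to $\theta$ satisfy
$$
\deg P^{(j)}w_0=\rho+(e-j)s\qquad(1\le j\le e).
$$

The operator of $N_2$ is that of $N$ plus $\eta(1+Y)$, where $Y$ sends $f_{e-1}$ to $f_0$ and kills the other $f_i$. Note that $Y$ strictly lowers degrees. If $w_0+\eta w'$ is the component of $g$ in $\widehat N_2$, it follows that
$$
P(w_0+\eta w')=\eta\,(Pw'+P'w_0+w''),\qquad\deg w''<\rho+(e-1)s,
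$$
where the operators on the right act on $\widehat N$.

Write $w'=\phi w_0$ with $\phi\in\mathbf C((x))$. By the Leibniz rule,
$$
Pw'=\sum_{j\ge1}\frac{\partial^j\phi}{j!}\,P^{(j)}w_0 .
$$
This is either zero or of degree $\rho+(e-1)s-\operatorname{ord}(\partial\phi)/e$. Since $\partial\phi$ has no constant term, that degree differs from the degree of $P'w_0$. No cancellation of leading terms is possible, so $Pw'+P'w_0+w''$ has degree at least $\rho+(e-1)s$. Thus $g_1:=z^{-eR}Pg$ satisfies (4.2).

We now treat both cases together. By Lemma 1 with $R=0$, the component of $g_1$ in $\widehat F$ is killed by a monic operator $Q$ of order $m'\le m$ with coefficients in $\mathcal O$. On $\widehat N$, this operator raises degrees by exactly $m's$. Hence
$$
z^{-m'R}Qg_1=\iota(w_2)\in\Lambda,\qquad\deg w_2\ge\deg w_1-m(R-s).
$$

Finally, $\Lambda$ contains $\iota(z^{-iR}\theta^iw_2)$ for $0\le i<e$. By (4.1), it therefore contains $\iota(w)$ whenever $\deg w\le\deg w_2-(e-1)(R-s)$. The lemma follows, because $\kappa e+m+e-1=n-1$. ∎

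**Lemma 13.** *Let $L\subset M$ be a logarithmic lattice. In Case 1, assume that no two eigenvalues of $\theta$ on $L/zL$ differ by a non-zero integer. Then there is $c\in\mathbf Z$ such that*
$$
\iota(z^cf_0)\in L\qquad\text{and}\qquad\pi(L)\subseteq\bigoplus_i z^c\,\mathbf C[z]f_i .
$$

*Proof.* We may complete at $0$. Let $L^0$ be the $\mathbf C[[z]]$-span of the standard basis of $M'$.

On $L^0/zL^0$, the operator $\theta$ is a single nilpotent Jordan block. This is clear in Case 1. In Case 2 the operator is $J+J^e$, where $J$ is the shift along the sequence $f_0,\dots,f_{e-1},\eta f_0,\dots,\eta f_{e-1}$, and $e\ge2$.

By the Frobenius method, $L^0$ has a basis $v_1,v_2,\dots$ with $\theta v_1=0$ and $\theta v_j=v_{j-1}$ for $j>1$. The only submodule of rank $e$ is spanned by $v_1,\dots,v_e$. So these vectors form a basis of $L^0\cap\iota(N)$.

Now $L$ lies between two multiples of the standard lattice of $M$ by powers of $z$. Decompose the finite-dimensional quotient of these two lattices into generalized eigenspaces of $\theta$. An integer eigenvalue $c$ corresponds to the span of the $z^cv_j$, on which $\theta$ is a single Jordan block. The eigenvalues coming from $F$ are not integers.

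It follows that $L$ is the direct sum of a lattice in $F$ and a lattice
$$
\bigoplus_j z^{c_j}\mathbf C[[z]]\,v_j,\qquad c_1\le c_2\le\cdots .
$$
The $c_j$ are eigenvalues of $\theta$ on $L/zL$, so they are all equal in Case 1. In either case, $c:=c_e$ has the required properties. ∎

**4.3. The lower bounds.**

*Proof of Theorem B.* Use Case 1 for (1) and Case 2 for (2). Let $b_1,\dots,b_n$ give a Birkhoff form of degree $R$, non-resonant in Case 1. Let $L$ and $\Lambda$ be their spans over $\mathbf C[z]$ and $\mathcal O$. Take $\rho$ and $c$ as in Lemmas 12 and 13.

The $\pi(b_j)$ generate $N$, so one of them has a non-zero coefficient at $f_{e-1}$. That coefficient lies in $z^c\mathbf C[z]$. Hence
$$
\rho\ge c+(e-1)s .
$$
On the other hand, $\iota(z^{c+1}f_0)$ is a non-zero element of $zL$, and $zL\cap\Lambda=0$. By Lemma 12,
$$
c+1>\rho-\kappa s-(n-1)(R-s).
$$
Combining the two inequalities gives $(n-1)(R-s)>(e-1-\kappa)s-1$, which is the assertion. ∎

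*Example 14.* For $r=1$, $e=6$ and $n=12$, Theorem B(2) gives $R\ge2$. For $r=3$, $e=3$ and $n=6$, it gives $R\ge4$. In both cases the system $N_2$ has no Birkhoff form of degree equal to its Poincaré rank.

*Proof of Theorem C.* Theorem A gives
$$
R(\lambda,r)\le R^0(\lambda,r)\le r+\lceil\lambda r\rceil+1=\lceil(1+\lambda)r\rceil+1 .
$$
For the lower bounds, put $n:=\lceil e/\lambda\rceil$. Then $e\le\lambda n$ and $n\ge e$. If $\lambda\le1/2$, then also $n\ge2e$. As $e\to\infty$, both lower bounds in Theorem B tend to $(1+\lambda)r$. Since degrees are integers, we get $R^0(\lambda,r)\ge\lceil(1+\lambda)r\rceil$ for all $\lambda$, and the same bound for $R(\lambda,r)$ when $\lambda\le1/2$. ∎
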